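# Analytic Construction of Isolated Steady States in Three-Dimensional Kolmogorov Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kolmogorov flow on the periodic cube, driven at the largest scale, is linearly stable at every Reynolds number. In two dimensions it also attracts every solution. We prove that this global stability fails in three dimensions: for all sufficiently small viscosities there are further smooth steady states, and their number tends to infinity with the Reynolds number. These states are disconnected from the laminar branch, so continuation from that branch cannot reach them. We obtain them from a transverse zero of a reduced amplitude function, and we show that this zero persists in the full Navier–Stokes equations. The proof uses no numerical computation.

## 1 Introduction

A shear flow may be linearly stable at every Reynolds number and still coexist with other steady flows. Such flows cannot bifurcate from the laminar one. They lie on *isolated branches*, and they are central to the present understanding of subcritical transition to turbulence.

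Nagata [2] computed such states in plane Couette flow. They are sustained by a feedback loop between streamwise rolls, streaks and waves, described by Waleffe [3] and, through matched asymptotics, by Hall and Smith [4] and Hall and Sherwin [5]. These results are numerical or formal. Proving that linearly stable shear flows are unstable to finite disturbances is among the problems listed by Yudovich [6], who poses it for pipe and Couette flow.

The basic example without walls is the Kolmogorov flow $\sin y\,e_x$ with equal periods. Meshalkin and Sinai [7] proved its linear stability. In two dimensions it is globally stable for every viscosity (Yudovich [8], Marchioro [9]). For the three-dimensional cube, van Veen and Goto [10] observed subcritical transition and computed a non-laminar equilibrium.

The closest rigorous results address other questions. Li, Wei and Zhang [11] bound the basin of attraction of a three-dimensional Kolmogorov flow from below. Coti Zelati, Elgindi and Widmayer [12] construct nearby steady states of the two-dimensional Euler equations. Van den Berg et al. [13] give computer-assisted proofs of periodic orbits under a different forcing. We know of no earlier proof that the three-dimensional Kolmogorov flow on the cube fails to be globally stable.

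Here we give such a proof. We follow the idea of Ponsioen, Pedergnana and Haller [1] for isolated forced responses of mechanical systems. They reduce the system to a slowly decaying mode, locate a nontrivial transverse zero of the reduced amplitude function, and check that this zero is not an artifact of truncation.

Their reduction uses a spectral submanifold, whose non-resonance conditions fail in our setting. We therefore reduce only the steady equations, using the roll–streak–wave decomposition of [3,4]. The main work is to show that the zero is non-spurious, because the inviscid limit is singular where the laminar velocity vanishes.

## 2 System set-up

We consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\nu Ue_x,\qquad \operatorname{div}u=0,\qquad U(y)=\sin y. \tag{2.1}$$
The velocity has zero mean, period $2\pi$ in $x$ and $y$, and period $2\pi/m$ in $z$, where $m\ge1$. For integer $m$, such a field is also periodic on the cube. Subscripts $x,y,z$ denote components, and $\perp$ denotes the $(y,z)$ components.

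The laminar solution is $Ue_x$. With the Leray projection $\mathbb P$, the linearized equation is $\partial_tw=-\mathcal Lw$, where
$$\mathcal Lw=\mathbb P\big[(U\partial_x-\nu\Delta)w+U'w_ye_x\big].$$

**Proposition 2.1.** *For every $\nu>0$, all eigenvalues of $-\mathcal L$ have real part at most $-\nu$.*

*Proof.* This is classical. Appendix A recalls the argument. ∎

The bound is attained by the wave
$$w_0=\sin x\;e_y,\qquad \mathcal Lw_0=\nu w_0.$$

We restrict to vector fields invariant under the isometries
$$(x,y,z)\mapsto(x,y,-z),\qquad(-x,-y,z),\qquad(x+\pi,\pi-y,z).$$
Both $Ue_x$ and $w_0$ have these symmetries.

The wave numbers in $(x,y,z)$ are $(k,n,l)\in\mathbb Z\times\mathbb Z\times m\mathbb Z$. We write $\kappa^2=k^2+l^2$ and $K^2=\kappa^2+n^2$. An overbar, $\langle\cdot\rangle$ and $\langle\cdot\rangle_z$ denote averages in $x$, $y$ and $z$, respectively. For functions of $y$, let
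$$\|g\|_{W^\theta}=\sum_n(1+|n|)^\theta|g_n|,\qquad W=W^0.$$

An $x$-independent streamwise velocity with our symmetries has the form
$$S=\sum_{l\ge0}s_l(y)\cos lz,\qquad s_l=\sum_{n>0\text{ odd}}\sigma_{nl}\sin ny.$$
Let $X$ be the space of these functions with norm $\sum(1+l)^{23/4}K^{9/4}|\sigma_{nl}|$. We split it as $X=X_{\ne}\oplus X_0$ into the parts with $l>0$ and $l=0$.

## 3 Reduced equations for the streak and the slowest wave

With $\delta=\nu^{1/2}$, we seek steady states of the form
$$u=(U+\delta S+\delta^2\Sigma)e_x+\nu\delta R+\nu(Aw_0+\delta w). \tag{3.1}$$
Here $S\in X_{\ne}$ is the streak, $\Sigma\in X_0$ is the mean-flow correction, and $A$ is the wave amplitude. The rolls $R=(0,R_y,R_z)$ do not depend on $x$. The remainder $w$ has zero $x$-average and is orthogonal to $w_0$. Both $R$ and $w$ are divergence-free.

For one harmonic $s(y)\cos lz$ of $S$, put $H_l=l^2-\partial_y^2$ and define
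$$H_la=-\frac{s''+(1+l^2)s}{U},\qquad (H_l+1)P=2(s'+U'a),\qquad b=l\;\mathrm{p.v.}\frac PU, \tag{3.2}$$
$$\rho_l=-\frac l2H_l^{-2}\big(b''+l^2b+2la'\big),\qquad 2G_l=(as'-sa'-2lsb)'+sa. \tag{3.3}$$
The functions in (3.2) describe the oblique wave that the streak scatters from $w_0$. This wave drives rolls with profile $\rho_l$, and it acts back on $w_0$ through $G_l$.

Define a linear operator $\mathcal K$ on $X_{\ne}$, a quadratic map $\mathcal M:X_{\ne}\to X_0$, and a quadratic form $\Gamma$ by
$$\mathcal KS=-\sum_lH_l^{-1}(U'\rho_l)\cos lz,\qquad \mathcal M(S)'=\frac12\sum_l\rho_ls_l,\qquad \Gamma(S)=\sum_l\langle G_l/U\rangle.$$
The appendices show that all three are bounded and that $\mathcal K$ is compact.

**Theorem 3.1.** *Fix $m$ and a bounded open subset of the complexification of $\mathbb R\times X_{\ne}\times X_0$ on which $A$ is bounded away from zero. For small $\nu$, there is an analytic map $\Phi_\nu$ on this set, real for real arguments, with the following properties.*

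*(i) As $\nu\to0$, $\Phi_\nu$ converges uniformly, with values in $X_{\ne}\times X_0\times\mathbb C$, to*
$$\Phi_0(A,S,\Sigma)=\Big(S-A^2\mathcal KS,\ \ \Sigma-A^2\mathcal M(S),\ \ 1+\Gamma(S)+\big\langle(\Sigma''+\Sigma)/U\big\rangle\Big).$$

*(ii) Every real zero of $\Phi_\nu$ gives a smooth steady solution (3.1) of (2.1), with*
$$\delta\|R+w\|_{C^0}+\nu\|R+w\|_{C^1}\to0\qquad(\nu\to0).$$

*Proof.* See Appendix C, which uses the linear estimates of Appendix B. ∎

## 4 Analytic criterion for isolated steady states

Suppose that $\mathcal KS_*=\lambda S_*$ with $\lambda>0$ and $S_*\ne0$ real, and put $\Sigma_*=\lambda^{-1}\mathcal M(S_*)$. The first two components of $\Phi_0$ vanish along the curve $(\lambda^{-1/2},\varepsilon S_*,\varepsilon^2\Sigma_*)$. On this curve, the third component is the amplitude function
$$1-Q\varepsilon^2,\qquad Q=-\Gamma(S_*)-\big\langle(\Sigma_*''+\Sigma_*)/U\big\rangle. \tag{4.1}$$
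It measures the viscous decay of the wave against the growth induced by a streak of amplitude $\varepsilon$.

**Theorem 4.1.** *Assume that $\lambda$ is an algebraically simple eigenvalue of $\mathcal K$ and that $Q>0$. Then the transverse zero $\varepsilon=Q^{-1/2}$ of (4.1) is non-spurious: for every sufficiently small $\nu$, equation (2.1) has a smooth steady solution with*
$$u=\big(U+\sqrt{\nu/Q}\,S_*\big)e_x+o(\nu^{1/2})\ \text{ in }C^1,\qquad u_y=\nu\lambda^{-1/2}\sin x+o(\nu)\ \text{ in }C^0.$$

*Proof.* See Appendix D. ∎

### 4.1 Leading-order formula for large spanwise wave number

For large $m$, the criterion can be checked by hand. For $\xi,\eta>0$, put
$$\omega=1+\xi^2,\qquad q_1=\xi-(1-\xi^2)\arctan\xi,\qquad q_2=1-\xi^2,$$
$$J(\xi,\eta)=q_1(\min(\xi,\eta))\,q_2(\max(\xi,\eta)),\qquad \mathbf J\sigma=\omega^{-3}\int_0^\infty J(\cdot,\eta)\sigma(\eta)\,d\eta.$$
The operator $\mathbf J$ is self-adjoint and Hilbert–Schmidt on $\mathcal H=L^2((0,\infty),\omega^3d\xi)$. For $\sigma\in\mathcal H$, let $Y(\xi)=\int_\xi^\infty\sigma$ and
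$$Q_\infty(\sigma)=\int_0^\infty\omega Y^2\,d\xi-2\int_0^\infty\!\!\int_0^\infty\max(\xi,\eta)Y(\xi)Y(\eta)\,d\xi\,d\eta. \tag{4.2}$$

**Theorem 4.2.** *(i) The largest eigenvalue $\lambda_1$ of $\mathbf J$ is positive and simple, and its eigenfunction $\sigma$ satisfies $Q_\infty(\sigma)>0$.*

*(ii) For all sufficiently large $m$, the assumptions of Theorem 4.1 hold with $S_*=s_m(y)\cos mz$. With a suitable normalization of $s_m$,*
$$2m^2\lambda\to\lambda_1,\qquad 2m^{-3}Q\to Q_\infty(\sigma)\qquad(m\to\infty).$$

*Proof.* See Appendix E. ∎

## 5 Application to the periodic cube

**Theorem 5.1.** *Consider (2.1) on $(\mathbb R/2\pi\mathbb Z)^3$. There is an $m_0$ such that, for every integer $m\ge m_0$ and every $0<\nu<\nu_0(m)$, there is a smooth steady solution*
$$u=\big(\sin y+\nu^{1/2}\tilde s_m(y)\cos mz\big)e_x+o(\nu^{1/2})\ \text{ in }C^1,\qquad \tilde s_m\ne0.$$
*In particular:*

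*(i) For all small $\nu$, the laminar flow is linearly stable but not globally attracting.*

*(ii) The number of steady states, modulo translations, tends to infinity as $\nu\to0$.*

*(iii) No connected set of steady solutions $(\nu,u)\in(0,\infty)\times H^2$ contains both a laminar and a non-laminar solution.*

*Proof.* Existence follows from Theorems 4.1 and 4.2, and together with Proposition 2.1 it gives (i). The leading terms for different $m$ have different spanwise wave numbers, which gives (ii). Since $\mathcal L$ is invertible for every $\nu$, the implicit function theorem shows that the laminar branch is open in the set of steady solutions. It is also closed, which gives (iii). ∎

## 6 Conclusion

We have shown that the two-dimensional global stability theorem for the Kolmogorov flow does not extend to three dimensions. The new states are exact solutions sustained by the roll–streak–wave feedback. Their streaks have size $\nu^{1/2}$ and their waves have size $\nu$. Since $m$ need not be an integer in Sections 3 and 4, they exist for every spanwise period.

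We have not computed $m_0$ or $\nu_0(m)$, and we have not determined the stability of these states. The construction relies on the slowly decaying wave $w_0$, so it does not settle the corresponding questions for Couette or pipe flow.

## A Proof of Proposition 2.1

Let $-\mathcal Lw=\lambda w$ with $\operatorname{Re}\lambda>-\nu$, and put $v=w_y$. Eliminating the pressure and using $U''=-U$ gives
$$\lambda\Delta v-\nu\Delta^2v+U\partial_x(\Delta+1)v=0.$$
Pairing with $(\Delta+1)v$ and taking real parts yields
$$\sum(\operatorname{Re}\lambda+\nu K^2)K^2(K^2-1)|\hat v|^2=0.$$
Since $K\ge1$, we get $(\Delta+1)v=0$. The equation then gives $v=0$, and the energy identity gives $w=0$. ∎

## B Estimates for the linearized flow

In Appendices B and C, $\nu$ is small and $M=\nu^{-1/3}$. The symbols $\lesssim$ and $O(\cdot)$ allow factors $C|\log\nu|^C$. Unless stated otherwise, constants do not depend on the wave numbers.

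### B.1 A three-term recurrence

Fix $k\ge1$ and $l$. For $k\le-1$, all definitions are reflected by $n\mapsto-n$. Put
$$\mu=\nu/k,\qquad d_n=\mu K_n^2,\qquad \vartheta_n=\min(|n|,1/d_n).$$
Then $d_n\ge2\nu|n|$, the weight $\vartheta$ is Lipschitz with constant $2$, and
$$\vartheta_nK_n^\theta\le\mu^{-(1+\theta)/3}\qquad(0\le\theta\le2).$$

For an even sequence $\tilde d$ with $d\le\tilde d\le d+2\mu$, let $T=iU+\tilde d$, that is,
$$(T\chi)_n=\tfrac12(\chi_{n-1}-\chi_{n+1})+\tilde d_n\chi_n.$$
This operator is invertible on $\ell^2$ and commutes with the reflection $\chi_n^*=(-1)^n\chi_{-n}$.

Its solutions have nearly alternating tails as $n\to+\infty$. We use a norm that does not charge such tails a derivative, in the spirit of radial-point estimates [14]:
$$\|g\|_{\mathcal Z}=\|g\|_W+\sum_{n\ge1}\vartheta_n\big(|g_n+g_{n+1}|+|g^*_n+g^*_{n+1}|\big).$$
Fourier multipliers $h$ with $|h_n|+|n||h_{n+1}-h_n|\le C$ are bounded on $\mathcal Z$. Moreover,
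$$\|g\|_{\mathcal Z}\lesssim\min\big(\|g\|_{W^1},\mu^{-1/3}\|g\|_W\big),\qquad \|\zeta g\|_{\mathcal Z}\lesssim\|\zeta\|_{W^1}\|g\|_{\mathcal Z}. \tag{B.1}$$
For the product bound, use $\vartheta_n\le\vartheta_{n-j}+2|j|$ when $n-j\ge1$, and $\vartheta_n\le|j|$ otherwise.

As in [7], define the positive continued fractions $r_n=1/(2\tilde d_n+r_{n+1})$ for $n\in\mathbb Z$. Put
$$\Pi_{i,j}=r_{i+1}\cdots r_j,\qquad \tilde r_n=(1+d_{n-1/2}^2)^{1/2}-d_{n-1/2}.$$

**Lemma B.1.** *We have $r_n\le2$ for $n\ge0$. For $1\le n\le j$,*
$$|r_n-\tilde r_n|\le C\mu(n+\mu^{-1/3}),\qquad |1-r_n|\le C/\vartheta_n, \tag{B.2}$$
$$\Pi_{n-1,j}\le\frac{C}{1+d_j}\,e^{-c(j-n)\min(d_j,1)}. \tag{B.3}$$

*Proof.* The residual $\epsilon_n=1/\tilde r_n-\tilde r_{n+1}-2\tilde d_n$ satisfies $|\epsilon_n|\le C\mu(1+n\min(d_n,1))$, and
$$r_n-\tilde r_n=r_n\tilde r_n\big(\epsilon_n-(r_{n+1}-\tilde r_{n+1})\big).$$
Suppose that $r_j\le2$ for all $j\ge n$, which holds for large $n$. Then $r_jr_{j+1}\le1/(1+d_j)$, so $\Pi_{n-1,j}\le2$. Iterating the last identity and summing by parts gives
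$$|r_n-\tilde r_n|\le2\sum_{j\ge n}|\epsilon_j|\exp\Big(-c\sum_{i=n}^j\min(d_i,1)\Big)\le C\mu(n+\mu^{-1/3}).$$
If $d_{n-1}\ge1/4$, then $r_{n-1}\le2$ directly. Otherwise $r_n\ge1-d_{n-1}-C\mu^{1/2}$, and again $r_{n-1}\le2$. Downward induction proves the bound $r_n\le 2$ and (B.2).

For (B.3), use $r_j\le C/(1+d_j)$ and group the other factors in pairs, noting that $d_i\ge d_j/4$ for $i\ge j/2$. ∎

Define the functional
$$\beta_0(g)=g_0+\sum_{j\ge1}\Pi_{0,j}(g_j+g_j^*).$$

**Lemma B.2.** *Let $\chi=T^{-1}g$. Then:*

*(i) $\|\tilde d\chi\|_W+\|U\chi\|_W+\sup|\chi_n|+\sum|\chi_n|/(1+|n|)\lesssim\|g\|_W$.*

*(ii) $\|K^\theta\chi\|_{\mathcal Z}\lesssim\mu^{-(1+\theta)/3}\|g\|_{\mathcal Z}$ for $0\le\theta\le2$.*

*(iii) $\|K^{-2}\chi\|_{\mathcal Z}+\kappa^{-1}|\beta_0(g)|\lesssim\|K^{-1}g\|_{\mathcal Z}$, and $\chi_0=\beta_0(g)/(\tilde d_0+r_1)$.*

*Proof.* (i) For a unit source at $j$, the solution is $\chi_n=(-1)^{n-j}\Pi_{j,n}\chi_j$ for $n\ge j$ and $\chi_n=\Pi_{-j,-n}\chi_j$ for $n\le j$, where
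$$\chi_j=\frac2{2\tilde d_j+r_{j+1}+r_{1-j}}\le2r_{|j|}\le4.$$
The identity $2\tilde d_n\Pi_{j,n}=\Pi_{j,n-1}-\Pi_{j,n+1}$ gives $\sum\tilde d_n|\chi_n|=1+\chi_j\le5$. This bounds the first two terms. The third follows from the telescoping inequality
$$\sup|\chi_n|\le2\|U\chi\|_W\qquad(\chi\in W). \tag{B.4}$$
For the fourth, split the sum at $|n|=1/\nu$, beyond which $d_n\ge1$.

For (ii) and (iii), reflection lets us consider only $n\ge1$. Put $E_n=r_n\chi_{n-1}+\chi_n$. The recurrence becomes $E_n=r_n(2g_n+E_{n+1})$, so
$$E_n=2\sum_{j\ge n}\Pi_{n-1,j}g_j=r_ng_n+\sum_{j\ge n}\Pi_{n-1,j}(g_j+r_{j+1}g_{j+1}).$$
We claim that
$$\sum_{n\ge1}K_n^{-\alpha}|E_n|\lesssim\|K^{-\alpha}g\|_{\mathcal Z}\qquad(\alpha=0,1). \tag{B.5}$$
By (B.2), the sum $\sum_j\vartheta_jK_j^{-\alpha}|g_j+r_{j+1}g_{j+1}|$ is controlled by the right-hand side. It therefore suffices to show
$$\sum_{n=1}^j(K_j/K_n)^\alpha\,\Pi_{n-1,j}\lesssim\vartheta_j.$$
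For $\alpha=0$, and for the terms with $n\ge j/2$, this follows by summing (B.3). For $n<j/2$, (B.3) gives $\Pi_{n-1,j}\le C\vartheta_j/j$, and $\sum_{n\le j}K_j/K_n\le Cj\log 2j$. When $j>1/\nu$, the exponential in (B.3) absorbs this logarithm. This proves (B.5).

By (B.2), we also have
$$|\chi_{n-1}+\chi_n|\le|E_n|+C|\chi_{n-1}|/\vartheta_n. \tag{B.6}$$

(ii) From (i), (B.5) and (B.6), we get $\sum_{n\ge1}|\chi_n+\chi_{n+1}|\lesssim\|g\|_{\mathcal Z}$. Splitting at $K=\mu^{-1/3}$ and using (i) gives $\|K^\theta\chi\|_W\lesssim\mu^{-(1+\theta)/3}\|g\|_W$. The bound on $\vartheta K^\theta$ now gives (ii).

(iii) The equation at $n=0$ reads $(\tilde d_0+r_1)\chi_0=\beta_0(g)$, and $\tilde d_0+r_1\ge1/4$. The term $n=1$ of (B.5) and its reflection bound $\beta_0(g)$. Next,
$$|\chi_n|\le2|\chi_0|+2\sum_{i=1}^n|E_i|,\qquad \sum_{n\ge i}K_n^{-2}\le C/K_i.$$
Hence (B.5) bounds $\|K^{-2}\chi\|_W$. The difference terms in the norm are bounded by (B.5) and (B.6). ∎

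### B.2 The resolvent

For vector fields with zero $x$-average, define
$$|f|_t=\sum_{k\ne0,\;l}\kappa^t\Big(\frac{|k|}{\kappa}\|f_x\|_{\mathcal Z}+\|f_y\|_{\mathcal Z}+\|f_z\|_{\mathcal Z}\Big),$$
$$\|w\|_t=|(U\partial_x-\nu\Delta)w|_t+|w_ye_x|_t,$$
where the $\mathcal Z$-norms are those of the $(k,l)$ Fourier mode. For $f$ with our symmetries, write
$$\mathcal L^{-1}\mathbb Pf=\nu^{-1}\beta(f)w_0+\mathcal Rf,\qquad \mathcal Rf\perp w_0.$$

**Lemma B.3.** *We have $\|\mathcal Rf\|_t\lesssim|f|_t$ and $|\beta(f)|\lesssim|f|_0$. If the $(k,l)=(\pm1,0)$ part of $f$ is $\operatorname{Im}(\hat fe^{ix})$, then $\beta(f)=\beta_0(\hat f_y+i\hat f_x')$, where $\beta_0$ is formed with the sequence $\tilde d$ in (B.7).*

*Proof.* Let $w=\mathcal Rf$, $v=w_y$ and $\chi=(K^2-1)v$. For $k\ge1$ and $\kappa>1$, eliminating the pressure gives
$$kT\chi=\kappa^2f_y-n(kf_x+lf_z),\qquad \tilde d=\frac{\mu K^4}{K^2-1}. \tag{B.7}$$
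For $\kappa=1$, set $\tilde d_0=d_0$. Then (B.7) holds with $f-\beta(f)w_0$ in place of $f$, and $\chi_0=0$. Lemma B.2(iii) gives the statements on $\beta$ and the bound $|ve_x|_t\lesssim|f|_t$.

The pressure satisfies $\Delta p=\operatorname{div}f-2U'\partial_xv$, so $|\nabla p|_t\lesssim|f|_t$. The momentum equation then bounds $(U\partial_x-\nu\Delta)w$. ∎

Lemma B.2(ii), with $\tilde d=d$, gives
$$|U\partial_xw|_t\lesssim\|w\|_t,\qquad \big||k|^{(2-\theta)/3}K^\theta w\big|_t\lesssim M^{1+\theta}\|w\|_t\quad(0\le\theta\le2). \tag{B.8}$$
The weight $\vartheta_n$ decreases with $\kappa$, while $\kappa^2\vartheta_n$ increases. For $t\ge3$ and $\zeta=\zeta(y,z)$, (B.1) therefore implies
$$|\zeta f|_t\lesssim\Big(\sum_l(1+|l|)^t\|\zeta_l\|_{W^1}\Big)|f|_t. \tag{B.9}$$
If $f$ is parallel to $e_x$, the exponent $t-1$ suffices in the sum. Multiplication by $e^{\pm ix}$, followed by removal of the $x$-average, is also bounded, because it preserves the sign of $k$.

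## C Proof of Theorem 3.1

### C.1 The equations

Let $B(f,g)=f\cdot\nabla g+g\cdot\nabla f$ and $\mathcal S=S+\delta\Sigma$. Let $(\cdot)_{\ne}$ denote removal of the $x$-average. On substituting (3.1), the $x$-dependent part of the steady equation becomes
$$w=\mathcal Rf,\qquad \beta(f)=\delta A, \tag{C.1}$$
where
$$-f=AB(\mathcal Se_x,w_0)+\delta B(\mathcal Se_x,w)+\nu B(R,Aw_0+\delta w)+\nu\big(AB(w_0,w)+\delta\,w\cdot\nabla w\big)_{\ne}.$$
The $x$-average gives the roll equation
$$\Delta R=\mathbb P\operatorname{div}\tau,\qquad \tau=A\,\overline{w_0\otimes w_\perp+w_\perp\otimes w_0}+\delta\,\overline{w_\perp\otimes w_\perp}+\delta R\otimes R, \tag{C.2}$$
and the streak equation
$$\Delta\mathcal S=U'R_y+\delta R\cdot\nabla\mathcal S+\nu A\,\overline{\sin x\,\partial_yw_x}+\nu\delta\,\overline{w\cdot\nabla w_x}. \tag{C.3}$$
Symmetry and incompressibility give $\langle R\rangle_z=0$. The $z$-average of (C.3) is thus
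$$\Sigma''=\partial_y\langle R_yS\rangle_z+\delta A\big\langle\overline{\sin x\,\partial_yw_x}\big\rangle_z+\nu\big\langle\overline{w\cdot\nabla w_x}\big\rangle_z. \tag{C.4}$$

### C.2 Elimination of $w$ and $R$

For $x$-independent fields, let $[\tau]=\sum_l(1+|l|)^6\|\tau_l\|_W$. This is an algebra norm.

Suppose $\|w\|_6\lesssim1$. By (B.8),
$$[\nabla R]\lesssim[\tau]\lesssim M+\delta M^2+\delta[R]^2.$$
Since $\delta M=\nu^{1/6}$, a contraction argument solves (C.2) for $R=R(w)$, with $[\nabla R]\lesssim M$.

The first two terms of $\tau$ have $[U\tau]\lesssim1$. Apply (B.4) to these terms and split the sum $\sum|\tau_n|/K$ at $|n|=M$. This gives $[R]\lesssim1+\delta[R]^2$, hence $[R]\lesssim1$.

We next estimate the terms of $f$. The function $\zeta=\mathcal S/U$ satisfies $\sum(1+|l|)^6\|\zeta_l\|_{W^1}\le C$, because $\|\sin ny/U\|_{W^\theta}\le Cn^{1+\theta}$. We have
$$B(\mathcal Se_x,w)=\zeta\,U\partial_xw+\big(w_y\partial_y\mathcal S+Uw_z\,\partial_z\zeta\big)e_x.$$
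Thus (B.1), (B.8) and (B.9) give, for $3\le t\le6$,
$$|B(\mathcal Se_x,w)|_t\lesssim\|w\|_t,\qquad |B(w_0,w)_{\ne}|_t\lesssim M^2\|w\|_t,\qquad |B(R,w_0)|_6\lesssim M^2. \tag{C.5}$$

For the other products, we pass from $W$ to $\mathcal Z$ by (B.1), at the cost of a factor $M|k|^{1/3}$. We put the weight on the factor with the larger $\kappa$.

- For that factor, (B.8) bounds $w_\perp$ by $M$, and $w_x$ with the full weight $\kappa^6$ by $M^2$. It bounds the gradient of each component, with that component's own weight, by $M^2$. These bounds include the factor $|k|^{1/3}$.
- The other factor has powers of $\kappa$ to spare, so its $x$- and $z$-derivatives cost nothing. For it, $w$, $\partial_yw$, $w_y$ and $\partial_yw_y$ are bounded by $M$, $M^2$, $1$ and $M$, respectively.

At lower weights, both factors have powers to spare. We obtain
$$|(w\cdot\nabla\tilde w)_{\ne}|_6\lesssim M^4\|w\|_6\|\tilde w\|_6,\qquad |(w\cdot\nabla\tilde w)_{\ne}|_t\lesssim M^3\|w\|_{t+3}\|\tilde w\|_{t+3}, \tag{C.6}$$
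$$|B(R,w)|_6\lesssim M^4,\qquad |B(R,w)|_3\lesssim M^2. \tag{C.7}$$
In the last bound, the term $R_y\partial_yw$ is estimated by (B.9)], using $\partial_yR_y=-\partial_zR_z$ and $[R]\lesssim1$. The remaining terms have $W$-norm $O(M)$.

Since $\nu\delta M^4=\nu^{1/6}$, these multilinear bounds and Lemma B.3 make $w\mapsto\mathcal Rf$ a contraction in $\|\cdot\|_6$ on the unit ball about $Aw_1$, where
$$w_1=-\mathcal RB(Se_x,w_0),\qquad \|w_1\|_7\lesssim1.$$
The fixed point is analytic in $(A,S,\Sigma)$ and satisfies
$$\|w-Aw_1\|_6\lesssim\nu^{1/6},\qquad \|w-Aw_1\|_3\lesssim\nu^{1/3}. \tag{C.8}$$

We define the three components of $\Phi_\nu$ as follows:

1. $S$ minus $\Delta^{-1}$ of the $l\ne0$ part of the right-hand side of (C.3).
2. $\Sigma$ minus $\partial_y^{-2}$ of the right-hand side of (C.4).
3. $1-\beta(f)/(\delta A)$.

A real zero gives a $C^1$ weak steady solution, which is smooth by elliptic regularity. Since $\|R+w\|_{C^0}\lesssim M$ and $\|R+w\|_{C^1}\lesssim M^2$, statement (ii) follows.

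### C.3 Removal of the higher-order terms

The field $w_1$ contains only modes with $k=\pm1$ and $l\ne0$. By (C.8), all other modes of $w$ are $O(\nu^{1/3})$ in $\|\cdot\|_3$.

A product of waves contributes to $k=\pm1$ only if one factor has even $k$. Also, $B(R,w_0)$ and $B(Se_x,w_0)$ have zero $z$-average. Hence (C.5)–(C.8) give
$$1-\frac{\beta(f)}{\delta A}=1+\beta\big(B(\Sigma e_x,w_0)+B(Se_x,w_1)\big)+O(\nu^{1/6}). \tag{C.9}$$

Let $\tau^1=\overline{w_0\otimes w_{1\perp}+w_{1\perp}\otimes w_0}$, and let $R^1$ solve $\Delta R^1=\mathbb P\operatorname{div}\tau^1$. Then
$$[U(\tau-A^2\tau^1)]\lesssim\nu^{1/6},\qquad[\tau-A^2\tau^1]\lesssim\nu^{1/6}M.$$
The multiplier taking $\tau$ to $R_y$ is bounded by $C|l|K^{-2}$, and its first differences in $n$ are bounded by $C|l|K^{-3}$. With (B.4), this gives, for each $l$,
$$\|K^{1/4}R_y\|_W\lesssim M^{1/4}\|U\tau\|_W+M^{-3/4}\|\tau\|_W,\qquad \|UR_y\|_{W^{3/2}}\lesssim|l|\,\|U\tau\|_W. \tag{C.10}$$
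Writing $R_yS=(S/U)(UR_y)$, we may therefore replace $R_y$ by $A^2R^1_y$ in the first terms of (C.3) and (C.4). The resulting error in $\Phi_\nu$ is $O(\nu^{1/12})$.

The other terms must be measured with the Fourier weight $(1+|l|)^{23/4}K^{1/4}$. We use (B.8), the inequality $\kappa^{3/4}K^{5/4}\le K^2$, and the splitting into two factors from Section C.2.

| Equation | Term | Bound |
|---|---|---|
| (C.3) | second | $\delta M$ |
| (C.3) | third, with $Aw_1$ | $\nu M^{9/4}$ |
| (C.3) | third, with $w-Aw_1$ | $\nu^{7/6}M^3$ |
| (C.3) | fourth | $\nu\delta M^{17/4}$ |
| (C.4) | second | $\delta\nu^{1/3}M^{9/4}$ |
| (C.4) | third | $\nu M^{9/4}$ |

Each bound is $O(\nu^{1/12})$.

### C.4 The inviscid limit

The remaining expressions are linear or quadratic in $S$, or linear in $\Sigma$. We may therefore take real arguments and treat each harmonic $s\cos lz$ separately. Write
$$w_{1y}=\operatorname{Im}(a^\nu e^{ix})\cos lz,\qquad w_{1z}=\operatorname{Im}(b^\nu e^{ix})\sin lz,\qquad R_y^1=\rho^\nu\cos lz,$$
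with wave pressure $\operatorname{Im}(iP^\nu e^{ix})\cos lz$. Put $F=s''+(1+l^2)s$ and $\chi=H_la^\nu$. Then
$$(iU+\tilde d)\chi=-iF,\qquad(H_l+1)P^\nu=2(s'+U'a^\nu),\qquad Ub^\nu=lP^\nu+i\,d\,b^\nu, \tag{C.11}$$
$$\rho^\nu=-\tfrac l2H_l^{-2}\operatorname{Re}\big((b^\nu)''+l^2b^\nu+2l(a^\nu)'\big).$$

For any fixed $\gamma>0$, the harmonics $l>\nu^{-\gamma}$ contribute $O(\nu^\gamma)$. For the linear term, this follows from $\|w_1\|_7\lesssim1$ and $\sum_n(K/l)^{1/4}lK^{-2}\le C$. For its limit $\mathcal K$, it follows from (E.2) below. The quadratic terms need at most the weight $l^4$ on each factor, by (C.5) and (C.10). For their limits, the same holds by the bounds in the next paragraphs.

It thus suffices to prove convergence at a rate $\nu^c$, for some $c>0$, with constants polynomial in $l$. We allow such constants for the rest of this appendix, and we put $N=\lfloor\nu^{-1/8}\rfloor$.

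*The oblique wave.* The function $F\in W^{1/4}$ is a sine series. If $F_N$ is its truncation at frequency $N$, then $F_N/U$ is a trigonometric polynomial with bounded coefficients. Hence
$$\|T(\chi+F_N/U)\|_W\lesssim N^{-1/4}+\nu N^3.$$
The $j$th coefficient of $(F-F_N)/U$ is $O(\max(|j|,N)^{-1/4})$. Lemma B.2(i) now gives
$$\|a^\nu-a\|_{W^1}+\|U(a^\nu-a)'\|_{W^1}+\|P^\nu-P\|_{W^2}\lesssim\nu^c. \tag{C.12}$$
The limits $a$ and $Ua'$ are bounded in $W^{9/8}$, while $P$ and $\zeta=s/U$ are bounded in $W^{5/4}$. In particular, $\|G_l\|_{W^{1/8}}\le Cl^2\|K^{9/4}s\|_W^2$.

*The rolls.* By symmetry, $\operatorname{Re}b^\nu$ is a sine series with even frequencies. Its $j$th coefficient is therefore determined by telescoping the last equation of (C.11) from frequency zero. It differs from that of $b$ by
$$O\big(\min(1,\nu^c+\nu j^3)\big)=O\big(\nu^{c'}j^{1/4}\big).$$
Thus $\rho^\nu\to\rho_l$ in $W^{1/4}$ at a power rate. Both $U\rho^\nu$ and $U\rho_l$ are bounded in $W^{3/2}$, as in (C.10), since $b$ has bounded coefficients and $Ub=lP$. By interpolation, $U\rho^\nu\to U\rho_l$ in $W^{5/4}$. This gives the first two components of $\Phi_0$.

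*The wave amplitude.* By Lemma B.3 and incompressibility, the $\beta$-term in (C.9) equals
$$\beta_0\Big(i\big(\Sigma''+\Sigma+\textstyle\sum_lG_l^\nu\big)\Big),$$
where $G^\nu_l$ is given by (3.3) with $a^\nu$ and $b^\nu$. By (C.11) and (C.12),
$$G_l^\nu=G_l-il(\zeta\,d\,b^\nu)'+O(\nu^c)\quad\text{in }W.$$
Lemma B.1 gives $|\Pi_{0,j}-1|\lesssim(j/M)^{1/8}$. For odd $j$, we have $\beta_0(i\sin jy)=\Pi_{0,j}$ and $\langle\sin jy/U\rangle=1$. Hence $\beta_0(iG_l)=\langle G_l/U\rangle+O(\nu^c)$, and likewise for $\Sigma''+\Sigma$.

It remains to prove that $\beta_0((\zeta\,d\,b^\nu)')=O(\nu^c)$. By (B.1) and Lemma B.2, this quantity is $O(\|\zeta\|_{W^1}\|P^\nu\|_{W^1})$. At a cost $O(\nu^c)$, we may thus replace $\zeta$ and $P^\nu$ by the truncations of $\zeta$ and $P$ at frequency $N$.

After this replacement, the terms of $\beta_0$ with $|j|\le2N$ contribute $O(\nu N^4)$. For $j>N$, we have $b_j^\nu=(-1)^{j-N}\Pi'_{N,j}b^\nu_N$, where $\Pi'$ is formed with $\tilde d=d$. The terms with $j>2N$ are therefore a summable combination of the series
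$$\sum_{j>2N}(-1)^jc_j,\qquad c_j=j\,d_{j-i}\,\Pi_{0,j}\,\Pi'_{N,j-i},\qquad|i|\le N.$$
By (B.3), the range $j>M\log^2\nu$ is negligible. Below this threshold, (B.2) gives $r_j=1+O(M^{-1})$ and $r_{j+1}-r_j=O(M^{-2})$ for both continued fractions. The second differences of $c_j$ are thus $O(M^{-2})$. Summing by parts twice bounds the series by $O(\nu N^3+M^{-1})$. Negative $j$ are treated by reflection. This proves statement (i). ∎

## D Proof of Theorem 4.1

The point $(A,S,\Sigma)=(\lambda^{-1/2},Q^{-1/2}S_*,Q^{-1}\Sigma_*)$ is a zero of $\Phi_0$. The derivative there is Fredholm of index zero, because $\mathcal K$ is compact.

Let $(\dot A,\dot S,\dot\Sigma)$ lie in its kernel. The first equation reads
$$(1-\lambda^{-1}\mathcal K)\dot S=2(\dot A/A)S.$$
Algebraic simplicity forces $\dot A=0$ and $\dot S=tS$ for some scalar $t$. The second equation then gives $\dot\Sigma=2t\Sigma$, and the third gives $-2t=0$. Thus the derivative is invertible.

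By Theorem 3.1 and Cauchy's estimates, $\Phi_\nu\to\Phi_0$ in $C^1$ near this point. The contraction principle gives real zeros of $\Phi_\nu$ converging to it. The stated expansions follow from (3.1) and Theorem 3.1(ii). ∎

## E Proof of Theorem 4.2

### E.1 The limiting eigenvalue problem

Since $J>0$ on $(0,1)^2$, the largest eigenvalue $\lambda_1$ is positive. An eigenfunction satisfies the Volterra equation
$$\lambda_1\omega^3\sigma(\xi)=q_1(\xi)\int_0^\infty q_2\sigma+\int_0^\xi\big(q_2(\xi)q_1(\eta)-q_1(\xi)q_2(\eta)\big)\sigma(\eta)\,d\eta.$$
It is determined by the number $\int q_2\sigma$, so $\lambda_1$ is simple.

Put
$$Z(\xi)=\int_\xi^\infty Y,\qquad \alpha^2=\int\omega Y^2,\qquad \alpha_0^2=\int Z^2.$$
The identity $\max(\xi,\eta)=\xi+\eta-\min(\xi,\eta)$ and the Cauchy–Schwarz inequality give
$$Q_\infty=\alpha^2+2\alpha_0^2-2Z(0)\int\xi^2\sigma,\qquad Z(0)^2\le2\alpha\alpha_0. \tag{E.1}$$
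We will show that $|\int\xi^2\sigma|\le0.7\,\alpha$.

Let $\mathbf J_+$ be defined like $\mathbf J$, with $q_2$ replaced by $\tilde q=q_2+2q_1/\pi$. Both $q_1$ and $\tilde q$ solve
$$-\Big(\frac{\omega g'}{4\xi^2}\Big)'+\frac g{2\xi^2}=0,$$
and $q_1'\tilde q-q_1\tilde q'=4\xi^2/\omega$. Moreover, $q_1=O(\xi^3)$ at zero and $\tilde q=O(1/\xi)$ at infinity.

For $\sigma$ of compact support in $(0,\infty)$, the function $g=\omega^3\mathbf J_+\sigma$ solves the same equation with right-hand side $\sigma$. Hence
$$\int g'Y=(\mathbf J_+\sigma,\sigma)_{\mathcal H}=\int\Big(\frac{\omega g'^2}{4\xi^2}+\frac{g^2}{2\xi^2}\Big)\ge\int\frac{g'^2}\omega.$$
By Cauchy–Schwarz and density, $0\le(\mathbf J_+\sigma,\sigma)_{\mathcal H}\le\alpha^2$ for all $\sigma\in\mathcal H$.

Let $e=q_1/\omega^3$ and $h=\xi^2-2q_1/\pi$. The substitution $\xi=\tan(\phi/2)=\cot(\psi/2)$ gives
$$\frac{q_1}\omega=\frac{\sin\phi-\phi\cos\phi}2,\qquad \frac{q_2}\omega=\cos\phi,\qquad h'=\frac2\pi(\psi-\sin\psi)\cot\frac\psi2.$$
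Elementary integration then yields
$$\|e\|_{\mathcal H}^2=\frac{5\pi}{32}+\frac{\pi^3}{48}>1,\qquad \operatorname{tr}\mathbf J_+=\frac5{16}-\frac{\pi^2}{48}<\frac19,\qquad \int\frac{h'^2}\omega=\frac7\pi-\frac{2\pi}3<0.366^2.$$

The eigenvalue equation is $\lambda_1\sigma=\mathbf J_+\sigma-\frac2\pi(e,\sigma)e$. Pairing it with $e$ and using $\lambda_1>0$, we find
$$\tfrac2\pi\|e\|^2\,|(e,\sigma)|\le|(\mathbf J_+\sigma,e)|\le\tfrac13\alpha\|e\|.$$
Consequently,
$$\Big|\int\xi^2\sigma\Big|=\Big|\tfrac2\pi(e,\sigma)+\int h'Y\Big|\le\big(\tfrac13+0.366\big)\alpha<0.7\,\alpha.$$
The last term of $Q_\infty$ in (E.1) is thus at most $2\alpha^{3/2}\alpha_0^{1/2}$ in absolute value. By the inequality of arithmetic and geometric means,
$$\alpha^2+2\alpha_0^2\ge4(2/27)^{1/4}\alpha^{3/2}\alpha_0^{1/2}>2\alpha^{3/2}\alpha_0^{1/2}.$$
This proves (i).

### E.2 The spectrum of $\mathcal K$

Let $s=\sum\sigma_n\sin ny$, with $n$ positive and odd. Below, $j$ is even. We have
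$$\frac{\sin ny}U=\sum_{|j|<n}e^{ijy},\qquad \mathrm{p.v.}\frac{\cos ny}U=2\sum_{j>n}\sin jy.$$
Expand $a$ in exponentials, $P$ in cosines, and $b$ and $\rho_l$ in sines. Equations (3.2) and (3.3) become
$$a_j=-\frac{\sum_{n>|j|}(1+l^2-n^2)\sigma_n}{j^2+l^2},\qquad P_n=\frac{2(a_{n-1}+a_{n+1}+n\sigma_n)}{n^2+l^2+1},\qquad b_j=2l\sum_{n<j}P_n,$$
$$\hat\rho_j=-\frac l2\,\frac{(l^2-j^2)b_j-4lja_j}{(j^2+l^2)^2},\qquad(\mathcal K_ls)_n=-\frac{\hat\rho_{n-1}+\hat\rho_{n+1}}{2(n^2+l^2)},$$
where $\mathcal K_l$ is the block of $\mathcal K$ with spanwise wave number $l$.

Take $s=\sin n_0y$, and put $\eta=n_0/l$ and $\xi=j/l$. Uniformly in $l\ge1$,
$$|a_j|\le C\frac{\omega(\eta)}{\omega(\xi)},\quad|b_j|\le C\omega(\eta),\quad|\hat\rho_j|\le\frac{C\omega(\eta)}{l\,\omega(\xi)},\quad|(\mathcal K_ls)_n|\le\frac{C\omega(\eta)}{l^3\omega(n/l)^2}. \tag{E.2}$$
Hence each block is compact in the $X$-norm, with norm at most $Cl^{-2}$. It follows that $\mathcal K$ is compact.

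As $l\to\infty$ with $\xi\ne\eta$ fixed, Riemann sums give
$$a_j\to-\frac{q_2(\eta)}{\omega(\xi)}\mathbf 1_{\xi<\eta},\qquad b_j\to-4q_2(\eta)\int_0^{\min(\xi,\eta)}\omega^{-2}+\frac{4\eta}{\omega(\eta)}\mathbf 1_{\eta<\xi}.$$
Since $q_1=2\xi/\omega-2q_2\int_0^\xi\omega^{-2}$, we obtain
$$l\hat\rho_j\to-J(\xi,\eta)/\omega(\xi)^2.$$

Identify $(\sigma_n)$ with the step function equal to $l\sigma_n/2$ on $|l\xi-n|<1$. By (E.2) and dominated convergence, $2l^2\mathcal K_l\to\mathbf J$ in the Hilbert–Schmidt norm of $\mathcal H$. Also by (E.2), the generalized eigenspaces of $\mathcal K_l$ for nonzero eigenvalues are the same in $\mathcal H$ and in $X$.

For large $m$, the block $\mathcal K_m$ therefore has a real, algebraically simple eigenvalue $\lambda$ with $2m^2\lambda\to\lambda_1$. For $l\ge2m$, the eigenvalues of $2m^2\mathcal K_l$ have real part at most $\lambda_1/4+o(1)$. Hence $\lambda$ is algebraically simple for $\mathcal K$.

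We normalize its eigenfunction $s=s_m$ so that the step functions converge to $\sigma$ in $\mathcal H$. By (E.2), they are bounded by $C\omega^{-2}$.

### E.3 The coefficient $Q$

For even, $\pi$-periodic $g\in W^1$, define the finite-part average
$$\langle g/U^2\rangle=-\sum_j|j|\,g_j.$$
For trigonometric polynomials, this equals the average along a line $\operatorname{Im}y=\text{const}\ne0$. On that line we may integrate by parts freely.

Differentiation shows that the solution $P$ of (3.2) satisfies
$$(1+l^2)P=U'a-Ua'+s'.$$
We integrate (3.3) by parts and use this relation to eliminate $a'$. With $\zeta=s/U$, the result is
$$\begin{aligned}
2\langle G_l/U\rangle&=\Big\langle-\frac{2ss'U'}{U^3}+\frac{2sa}U+\frac{2sPU'}{U^3}\Big\rangle\\
&=-3\Big\langle\frac{\zeta^2}{U^2}\Big\rangle+2\langle\zeta^2+\zeta a\rangle+2\Big\langle\frac{\zeta PU'}{U^2}\Big\rangle.
\end{aligned} \tag{E.3}$$
By continuity, the final identity extends from trigonometric polynomials to $s\in W^{9/4}$.

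For $s=s_m$, the formulas of Section E.2 give
$$\|\zeta\|_{W^\theta}\le Cm^{1+\theta},\qquad\|P\|_{W^\theta}\le Cm^{\theta-1}\qquad(\theta=0,1),$$
and the coefficients of $\zeta$ and $a$ are bounded. The last two terms in (E.3) are therefore $O(m)$.

The coefficients $\zeta_j=\sum_{n>|j|}\sigma_n$ approach $Y(|j|/m)$ and are bounded by $C\omega(j/m)^{-3/2}$. Let $I$ denote the double integral in (4.2). Dominated convergence gives
$$m^{-3}\langle\zeta^2/U^2\rangle=-m^{-3}\sum_{i,j}|i+j|\,\zeta_i\zeta_j\to-I.$$

For the mean flow, we have $\Sigma_*'=\rho_ms/(2\lambda)$ and $U'\rho_m=-\lambda H_ms$. Integration by parts gives
$$-2\langle\Sigma_*''/U\rangle=\Big\langle\frac{sH_ms}{U^2}\Big\rangle=\sum_j\zeta_j\sum_{n>|j|}(n^2+m^2)\sigma_n.$$
After division by $m^3$, this converges to
$$\int_0^\infty Y(\xi)\Big(\int_\xi^\infty\omega\sigma\Big)d\xi=\int_0^\infty\omega Y^2+I.$$
Finally, (E.2) gives
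$$|\langle\Sigma_*/U\rangle|\le\lambda^{-1}\|\rho_m\|_W\|s\|_W=O(m^2).$$

Substituting these limits into (4.1), we conclude that
$$2m^{-3}Q\to-3I+\int\omega Y^2+I=Q_\infty(\sigma)>0.$$
This proves (ii). ∎
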